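\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corol}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\let\epsi\varepsilon

\title{Deforming complete $3$-manifolds of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an orientable $3$-manifold which is a connected sum, along a locally finite graph, of closed manifolds and open solid tori. We prove that the space of complete metrics of positive scalar curvature on $M$ is empty or path-connected. We assume neither a positive lower bound on the scalar curvature nor bounded geometry, and we do not divide by the diffeomorphism group. In particular, such metrics are unique up to isotopy on the interior of any compact orientable $3$-manifold. The main case is $S^1\times\RR^2$, which has no complete metric of uniformly positive scalar curvature. There the proof constructs an exhaustion by mean convex solid tori and glues flat cylinders to them conformally.
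\end{abstract}

\section{Introduction}

\subsection{Earlier results}

For a manifold $M$, let $\cP(M)$ be the space of complete Riemannian metrics of positive scalar curvature on $M$, with the $C^\infty_{loc}$ topology. A path in $\cP(M)$ is called an \emph{isotopy}. One wants to know when $\cP(M)$ is nonempty, and whether its elements are then unique up to isotopy.

For closed orientable $3$-manifolds, existence was settled by Schoen--Yau, Gromov--Lawson and Perelman. Marques~\cite{Mar} proved uniqueness up to isotopy and diffeomorphism. We will use the following two strengthenings of his theorem.

\begin{theo}[Bamler--Kleiner~\cite{BK}, Carlotto--Li~\cite{CL}]\label{thm:compact}
Let $N$ be a compact orientable $3$-manifold. If $N$ is closed, then $\cP(N)$ is empty or contractible. If $\partial N\neq\emptyset$, the same holds for the space of metrics with positive scalar curvature and strictly mean convex boundary.
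\end{theo}

On open manifolds, the first results concerned \emph{uniformly} positive scalar curvature. An orientable $3$-manifold with a complete metric satisfying $R\ge1$ is a connected sum of spherical manifolds along a locally finite graph. This was proved by Bessi\`eres--Besson--Maillot~\cite{BBM} for metrics of bounded geometry, and by Gromov~\cite{Gro} and J.~Wang~\cite{Wang} in general. The corresponding uniqueness result is the starting point of this article.

\begin{theo}[Bessi\`eres--Besson--Maillot--Marques~\cite{BBMM}]\label{thm:BBMM}
On a connected orientable $3$-manifold, the moduli space of complete metrics with bounded geometry and $R\geq1$ is empty or path-connected.
\end{theo}

Without a uniform bound, existence was a long-standing problem of Yau. After progress by J.~Wang and by Chodosh--Lai--Xu~\cite{CLX}, among others, it has recently been solved.

\begin{theo}[You--Zhang~\cite{YZ2}]\label{thm:YZ}
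A connected orientable $3$-manifold $M$ has $\cP(M)\ne\emptyset$ if and only if it is a connected sum, along a countable graph, of spherical manifolds and copies of $S^2\times S^1$, $\RR^3$ and $S^1\times\RR^2$.
\end{theo}

We know of no uniqueness result in this setting, apart from those which prescribe the geometry at infinity, as in the asymptotically flat case treated in~\cite{Mar}.

\subsection{Main results}

\emph{All $3$-manifolds are smooth and orientable. They need not be connected, and have no boundary unless we say so.}

\medskip

A \emph{spherical system} in $M$ is a locally finite family $\cS$ of disjoint embedded $2$-spheres. We write $M_\cS$ for the manifold obtained by cutting along $\cS$ and capping each new boundary sphere with a ball. We say that $M$ has \emph{locally finite type} if, for some $\cS$, every component of $M_\cS$ contains finitely many caps and is either closed or diffeomorphic to $S^1\times\RR^2$. In other words, $M$ is a connected sum of such manifolds along a locally finite graph. Note that $\RR^3$ has locally finite type.

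\begin{theo}\label{thm:main}
Let $M$ be a connected $3$-manifold of locally finite type. Then $\cP(M)$ is empty or path-connected.
\end{theo}

\begin{corol}\label{cor:main}
Any two complete metrics of positive scalar curvature on a connected $3$-manifold $M$ are isotopic in each of the following cases:
\begin{enumerate}[(i)]
\item $M$ is the interior of a compact manifold;
\item $M$ is irreducible;
\item $M$ carries some complete metric of uniformly positive scalar curvature.
\end{enumerate}
\end{corol}

Case (iii) contains all the manifolds to which Theorem~\ref{thm:BBMM} applies. On them, every complete metric with $R>0$ can thus be deformed to one with $R\geq 1$ and bounded geometry, whatever its behaviour at infinity.

\begin{rem}
One family in Theorem~\ref{thm:YZ} is not covered: the sums in which infinitely many summands have to be attached to a single copy of $S^1\times\RR^2$. We also prove nothing about higher homotopy groups. Finally, our isotopies need not preserve bounded geometry or uniform positivity, so Theorem~\ref{thm:main} does not formally imply Theorem~\ref{thm:BBMM}.
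\end{rem}

\subsection{Strategy of proof}

In~\cite{BBMM}, Ricci flow with surgery becomes extinct in finite time and cuts the manifold into compact pieces. In our setting there need not be a complete Ricci flow, and the open solid torus
$$W=S^1\times\RR^2$$
cannot be cut into compact pieces by spheres. We deal with spheres by conformal methods, which reduce Theorem~\ref{thm:main} to the closed case and the case of $W$.

On $W$ the basic operation is the following. Let $D\subset W$ be a compact solid torus with mean convex boundary. By uniformisation, a flat half-cylinder $T^2\times[0,\infty)$ can be glued conformally to $\partial D$, and the resulting conformal class contains a complete metric with $R>0$. By Theorem~\ref{thm:compact}, all metrics obtained in this way are isotopic. To reach a given $g\in\cP(W)$, we let $D$ grow continuously until it fills $W$.

The difficulty is to find such a continuous family. A discrete exhaustion by mean convex domains is not enough: a mean convex deformation of a large domain can get stuck on a long stable minimal surface with boundary in a fixed compact set. We show that these surfaces cannot be arbitrarily long, by examining the annular ends of their limit. If all the ends are null-homologous in the end of $W$, harmonic functions give a contradiction. If one is not, we apply the Gauss--Bonnet formula to a minimal surface spanning the narrow region between the limit and one of its approximations.

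\subsection{Main technical results}

For a finite spherical system $\cS$, the connected sum construction defines a map
$$\#_\cS:\pi_0\cP(M_\cS)\to\pi_0\cP(M),$$
described in Subsection~\ref{subsec:sums}. Our first result holds on every $3$-manifold.

\begin{main}\label{thm:A}
For every $3$-manifold $M$ and every finite spherical system $\cS$, the map $\#_\cS$ is surjective.
\end{main}

The sets $S^1\times\bar B_r\subset W$ are called \emph{standard solid tori}. A metric is \emph{parabolic} if there are compactly supported functions converging locally to $1$ whose Dirichlet energies tend to $0$.

\begin{main}\label{thm:B}
Every metric in $\cP(W)$ is conformal to a parabolic metric $g\in\cP(W)$ for which there is a smooth proper function $\rho:W\to[0,\infty)$ with the following properties. For large $t$, let $D_t$ be the component of $\{\rho\le t\}$ containing $S^1\times\{0\}$.
\begin{enumerate}[(i)]
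\item Along $\partial D_t$, the trace of $\nabla^2\rho$ on every $2$-plane is positive.
\item For $t$ outside a closed discrete set, $D_t$ is a strictly mean convex solid torus isotopic to a standard one.
\item For the remaining $t$, the set $\partial D_t$ contains exactly one critical point. It is nondegenerate of index $1$, and crossing it joins a ball to the solid torus.
\end{enumerate}
\end{main}

\begin{main}\label{thm:C}
The space $\cP(S^1\times\RR^2)$ is path-connected.
\end{main}

Section~\ref{sec:conformal} sets up the conformal constructions. In Section~\ref{sec:A} we prove Theorem~\ref{thm:A} and deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:A} and~\ref{thm:C}. Section~\ref{sec:ends} contains the analysis on the end of $W$. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:B} and~\ref{sec:C}.

\section{Conformal gluing and conformal sums}\label{sec:conformal}

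\subsection{Positive metrics}

Let $(M,g)$ be a Riemannian $3$-manifold, possibly with compact boundary. Mean curvature $H$ is computed with the outward normal $\nu$, so that Euclidean balls have $H>0$. Set $L=-8\Delta+R$ and, for compactly supported $\varphi$,
$$Q_g(\varphi)=\int_M(8|\nabla\varphi|^2+R\varphi^2)+2\int_{\partial M}H\varphi^2 .$$
The metric $u^4g$ has scalar curvature $u^{-5}Lu$ and mean curvature $u^{-3}(Hu+4\partial_\nu u)$, and $Q_{u^4g}(\varphi)=Q_g(u\varphi)$. Equivalently,
\begin{equation}\label{eq:ground}
Q_g(\varphi)=\int_M\Big(8u^2\Big|\nabla\frac\varphi u\Big|^2+\frac{Lu}u\varphi^2\Big)+2\int_{\partial M}\Big(H+4\frac{\partial_\nu u}u\Big)\varphi^2 .
\end{equation}

In coordinates, $R\,dV=(\partial_iV^i+F)\,dx$, where $V$ is linear and $F$ is quadratic in the first derivatives of $g$. After an integration by parts, $Q_g$ therefore makes sense when $g$ is only of class $W^{1,4}$ on a compact part of the interior (compare~\cite{LL}). By the Sobolev inequality, the contribution of that part is a bounded form on $H^1$ which depends continuously on $g\in W^{1,4}$.

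\begin{defi}
A complete metric $g$ is \emph{positive} if it is smooth with $R>0$ outside a compact set, and $Q_g(\varphi)\ge c\int(|\nabla\varphi|^2+R_*\varphi^2)$ for some $c>0$. Here $R_*$ is a positive continuous function equal to $R$ outside a compact set.
\end{defi}

Positivity is preserved by compactly supported conformal changes, and by $W^{1,4}$-small changes on a fixed compact subset of the interior. On a compact manifold, a smooth metric is positive if and only if it is conformal to one with $R>0$ and $H>0$. Using a first eigenfunction, the conformal factor can be chosen continuously in families.

Suppose that boundary components are identified in pairs by conformal diffeomorphisms. Rescale the metric near them so that the identifications become isometries, and glue using normal collars. The result is a Lipschitz metric whose form is the sum of the forms of the pieces, boundary terms included. We call this \emph{conformal gluing} (compare~\cite{AB}). A conformal gluing of positive pieces is positive.

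\begin{lem}\label{lem:class}
A positive metric $g$ on a manifold $M$ without boundary determines a class $[g]\in\pi_0\cP(M)$. If $g$ is conformal to a metric of $\cP(M)$, then $[g]$ is the class of that metric. Moreover, $[g]$ is constant along $W^{1,4}$-continuous paths of positive metrics which are fixed outside a compact set.
\end{lem}

\begin{proof}
Suppose first that $g$ is smooth. For $\sigma\in C_c^\infty$, let $G\sigma$ be the solution of $Lw=\sigma$ in the completion of $C^\infty_c$ for $Q_g$. If $\sigma\geq0$, testing with the negative part shows that $G\sigma\ge0$. If also $R+\sigma>0$, then $(1+G\sigma)^4g\in\cP(M)$. Two conformal metrics $u_0^4g$ and $u_1^4g$ of $\cP(M)$ are isotopic through $((1-s)u_0+su_1)^4g$, so this defines $[g]$.

Along a smooth path which is fixed outside a compact set, $\sigma$ can be kept constant and $G\sigma$ varies continuously. The general case follows by smoothing, since positivity is an open condition.
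\end{proof}

\begin{lem}\label{lem:ball}
Suppose that $g$ is complete, with $R>0$, and $H>0$ on $\partial M$. Suppose also that $g=v^4|dx|^2$ in a chart centred at $p$, modelled on a half-space if $p\in\partial M$. Then the complement of $\{|x|<r\}$ is positive for all small $r$, uniformly in compact families.
\end{lem}

\begin{proof}
Replace $v$ by $v+2rv(0)\chi/|x|$, where $\chi$ is a fixed radial cutoff function equal to $1$ near $p$. For small $r$ this keeps $R>0$ and $H>0$. On $\{|x|=r\}$, the new mean curvature has the sign of $-\frac2r+\frac{8}{3r}+O(1)$.
\end{proof}

\subsection{Conformal sums}\label{subsec:sums}

We use a version of Kobayashi's connected sum~\cite{Ko}. Let $\cS$ be a finite spherical system in $M$. Around each cap of $M_\cS$ fix a chart $B_2\subset\RR^3$ in which the cap is $B_1$, in such a way that $M$ is recovered by gluing with the inversion $x\mapsto x/|x|^2$. The centres of the charts are called \emph{tips}. A metric is \emph{prepared} if it is conformal to $|dx|^2$ near each tip.

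\begin{lem}\label{lem:prepare}
Every metric in $\cP(M_\cS)$ is isotopic to a prepared one. An isotopy with prepared endpoints can be replaced by an isotopy of prepared metrics with the same endpoints. These changes take place in arbitrarily small neighbourhoods of the tips.
\end{lem}

\begin{proof}
Near a tip, set $v=(\det g)^{1/12}+c|x|^2$, choosing $c$ so that $v^4|dx|^2$ and $g$ have the same scalar curvature at $0$. There is a unique $2$-jet of diffeomorphism fixing $0$, with symmetric positive linear part, which pulls back the $1$-jet of $g$ to that of $v^4|dx|^2$. Realise it by a diffeotopy supported near $0$, so that the two $1$-jets agree.

All convex combinations of the two metrics now have the same positive scalar curvature at $0$. Interpolate between them with a cutoff $\zeta$ of small support, equal to $1$ near $0$, for which $|x||\nabla\zeta|+|x|^2|\nabla^2\zeta|$ is small. This keeps $R>0$. The construction is continuous along a path, and it does nothing to a prepared metric if the support of $\zeta$ is small enough.
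\end{proof}

Let $g$ be prepared, equal to $v_\pm^4|dx_\pm|^2$ on $\{|x_\pm|\le a\}$ around a pair of corresponding tips. For small $r$, glue by $x_-=r^2x_+/|x_+|^2$. On the resulting neck, use the metric $u^4|dx_+|^2$ with
$$u=\chi(x_-)\,v_+(x_+)+\chi(x_+)\,\frac r{|x_+|}\,v_-(x_-),$$
where $\chi=1$ on $B_{a/2}$ and $\chi=0$ near $\partial B_a$. Without the cutoffs both terms are strictly superharmonic, and each is cut off only where it is $O(r)$ relative to the other. So for small $r$ we get a metric in $\cP(M)$, the glued manifold being identified with $M$ by radial diffeomorphisms.

Different choices of $a$, $\chi$ and $r$ give metrics which are isotopic by a deformation of the necks only. By Lemma~\ref{lem:prepare} we obtain a well-defined map $\#_\cS$ on $\pi_0$. Its image does not depend on the charts, by uniqueness of collars and because $\mathrm{Diff}^+(S^2)$ is connected. Since the construction is local,
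\begin{equation}\label{eq:factor}
\#_{\cS\sqcup\cS'}=\#_\cS\circ\#_{\cS'},
\end{equation}
where on the right $\cS'$ is viewed as a system in $M_\cS$.

\begin{lem}\label{lem:neutral}
Let $g\in\cP(M)$, and let $\Sigma\subset M$ be a finite disjoint union of spheres and projective planes such that $M$ cut open along $\Sigma$ is positive. Let $\cS$ consist of the spheres of $\Sigma$ and the boundaries of tubular neighbourhoods of its projective planes. Then $[g]$ lies in the image of $\#_\cS$.
\end{lem}

\begin{proof}
Along each sphere, insert a round cylinder $S^2\times[-\ell,\ell]$ by conformal gluing. Along each projective plane, insert the quotient of this cylinder by $(x,t)\mapsto(-x,-t)$. Letting $\ell$ grow from $0$ to $2$ gives a $W^{1,4}$-continuous path of positive metrics on $M$ starting at $g$.

At $\ell=2$ the spheres $S^2\times\{1\}$ represent $\cS$, and the manifold cut along them is positive. This remains true after smoothing near $t=\pm2$. Capping with round hemispheres gives a positive metric on $M_\cS$, conformal to a prepared metric $\hat g\in\cP(M_\cS)$. Up to a conformal factor, the sum built from $\hat g$ is obtained by lengthening the inserted cylinders. By Lemma~\ref{lem:class}, its class is $[g]$.
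\end{proof}

\begin{corol}\label{cor:trivial}
If the sphere $S$ bounds a ball in $M$, then $\#_{\{S\}}$ is surjective.
\end{corol}

\begin{proof}
Make the metric conformally flat near a point of the ball, as in Lemma~\ref{lem:prepare}. After a diffeotopy, $S$ is a small coordinate sphere about this point. Apply Lemmas~\ref{lem:ball} and~\ref{lem:neutral}.
\end{proof}

\section{Splitting along spheres: proof of Theorem~\ref{thm:A}}\label{sec:A}

\subsection{Enclosing bubbles}\label{subsec:bubbles}

We use Gromov's $\mu$-bubbles; see~\cite{Gro,ChL} for existence and regularity. Write $|\partial E|$ for the perimeter of a set $E$. If $\partial E$ is a stable critical point of $|\partial E|-\int_Ef$, then $H=f$, and each component $\Sigma$, with Gauss curvature $K_\Sigma$, satisfies
\begin{equation}\label{eq:stab}
\int_\Sigma|\nabla\psi|^2+K_\Sigma\psi^2\ \ge\ \int_\Sigma\Big(\frac R2+\frac34f^2-|\nabla f|\Big)\psi^2 .
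\end{equation}

Let $M$ be connected and open, let $g\in\cP(M)$, and let $K\subset M$ be a compact connected domain. Fix a compactly supported function $h\ge0$ which is sufficiently large on a neighbourhood of $K$.

Given a compact set $K'\supset\supp h$, choose a smooth proper function $\tau$, bounded below, with $|\nabla\tau|\le1$ and $\tau<0$ on $K'$. Let $b\geq0$ be a nonzero function supported in $(0,1)$ and so small that $b(\tau)\le R/4$. The solution of $\kappa'=\kappa^2/4+b$ which vanishes on $(-\infty,0]$ blows up at a finite value, which we may take to be a regular value of $\tau$. The function $k=\kappa(\tau)$ vanishes on $K'$ and satisfies
\begin{equation}\label{eq:shield}
|\nabla k|\le(k^2+R)/4 .
\end{equation}
The functional $|\partial E|-\int_E(h-k)$ has a minimiser $E$, which is a smooth compact domain containing $K$ in its interior. We call it an \emph{enclosing bubble}. By~\eqref{eq:stab} and~\eqref{eq:shield}, every component of $\partial E$ on which $h$ vanishes is a sphere.

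The idea of the next lemma is due to Z.~Wang and Zhu~\cite{WZ}. See Chen~\cite{Chen} for a closely related statement.

\begin{lem}\label{lem:convexify}
On the component $E_0$ of $E$ containing $K$ there is a function $u>0$ with $Lu>0$, such that $\partial_\nu u\ge0$ and $Hu+4\partial_\nu u>0$ on $\partial E_0$.
\end{lem}

\begin{proof}
For a smooth function $F\ge0$ on $E_0$, compare $E$ with $E\setminus\{F>t\}$ and integrate in $t$. This gives $\int_{\partial E_0}F\le\int_{E_0}|\nabla F|+(h-k)F$. Take $F=k\varphi^2$. Since $hk=0$, we get
$$\int_{\partial E_0}k\varphi^2\le\int_{E_0}2k|\varphi||\nabla\varphi|+(|\nabla k|-k^2)\varphi^2\le\int_{E_0}\frac43|\nabla\varphi|^2+\frac R4\varphi^2 .$$
Hence, for small $\epsi>0$, the first eigenvalue of $L$ with the boundary condition $4\partial_\nu u=(k+\epsi)u$ is positive. As $H\geq-k$, the first eigenfunction has the required properties.
\end{proof}

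\subsection{Proof of Theorem~\ref{thm:A}}

Let $N$ be a compact $3$-manifold, possibly with boundary. A finite spherical system $\cS'$ in its interior is \emph{full} if every component of $N_{\cS'}$ is irreducible. Full systems exist by Kneser's theorem. Adding a disjoint sphere preserves fullness. So does surgery along a disc, which replaces a sphere $S'$ by two spheres $S_1,S_2$. Indeed, the three spheres bound a thrice-punctured $S^3$, so dropping $S'$ after adding $S_1$ and $S_2$ only performs a connected sum with $S^3$.

By~\eqref{eq:factor} it suffices to prove the theorem for a single sphere $S$ in a connected manifold $M$. Let $g\in\cP(M)$. If $M$ is closed, set $N=M$ and $u=1$. Otherwise, let $N=E_0$ and $u$ be given by Lemma~\ref{lem:convexify} for some $K\supset S$.

The manifold $(N,u^4g)$ has strictly mean convex boundary. We minimise area in the isotopy class of a full system. By Meeks--Simon--Yau~\cite{MSY}, there is a disjoint union $\Sigma$ of minimal spheres and projective planes in $\Int N$ with the following property. After isotopies and surgeries along discs, the system consists of spheres contained in balls disjoint from the others, and parallel copies of the system $\cS'$ associated with $\Sigma$ as in Lemma~\ref{lem:neutral}. Therefore $\cS'$ is full.

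Let $\varphi$ be a function on $M$ cut along $\Sigma$, and apply~\eqref{eq:ground} to the part lying in $N$. The terms on $\Sigma$ vanish by minimality, so
$$Q_g(\varphi)=\int_{M\setminus N}(8|\nabla\varphi|^2+R\varphi^2)+\int_N\Big(8u^2\Big|\nabla\frac\varphi u\Big|^2+\frac{Lu}u\varphi^2\Big)+8\int_{\partial N}\frac{\partial_\nu u}u\varphi^2 .$$
Thus the cut manifold is positive, and $[g]$ is in the image of $\#_{\cS'}$ by Lemma~\ref{lem:neutral}.

Among full systems $\cS'$ in $N$ which are transverse to $S$ and have this last property, choose one meeting $S$ in the fewest circles. Any sphere in $N$ disjoint from $\cS'$ bounds a ball in $M_{\cS'}$. By Corollary~\ref{cor:trivial} and~\eqref{eq:factor}, it can be added to $\cS'$ without losing the property. By~\eqref{eq:factor}, spheres can also be dropped. If $\cS'$ met $S$, surgery along an innermost disc of $S$ would therefore contradict our choice. So $S$ is disjoint from $\cS'$. We add $S$ and drop all the other spheres. \qed

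\subsection{Reduction of the main theorem to Theorem~\ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X_1,X_2,\dots$ be the components of $M_\cS$, for a system $\cS$ as in the definition of locally finite type. Let $\cS_j$ be the finite set of spheres adjacent to $X_1,\dots,X_j$. Assume that $\cP(M)\neq\emptyset$. By Theorem~\ref{thm:A} applied to $\cS_j$, each $\cP(X_j)$ is nonempty. It is path-connected by Theorems~\ref{thm:compact} and~\ref{thm:C}.

Choose prepared metrics $g_j\in\cP(X_j)$, scaled so that distinct cap charts are at distance at least $1$, and fix gluing parameters for each neck. This gives a metric $g_*$ on $M$ with $R>0$. A divergent path either stays eventually in one summand or crosses infinitely many, so $g_*$ is complete.

Let $g\in\cP(M)$. We claim that it can be isotoped successively to metrics which are sums along $\cS_j$, with summands $g_1,\dots,g_j$ on $X_1,\dots,X_j$, and with the fixed parameters on the necks among these. Suppose that this has been done for $j-1$. Apply Theorem~\ref{thm:A} to $\cS_j\setminus\cS_{j-1}$ in the remaining components of $M_{\cS_{j-1}}$. Then isotope the metric on $X_j$ to $g_j$, and adjust the necks. By the locality of the construction in Subsection~\ref{subsec:sums}, this changes nothing on $X_1,\dots,X_{j-1}$, except in the charts of necks leading to other summands.

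Perform the $j$th step during the time interval $[1-\frac1j,1-\frac1{j+1}]$, as in~\cite[Section~4]{BBMM}. On each compact set the path is eventually equal to $g_*$. Hence it extends to an isotopy from $g$ to $g_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume that $\cP(M)\ne\emptyset$, and we check that $M$ has locally finite type. In case (iii) this is the classification in~\cite{Gro,Wang}. In case (ii), Theorem~\ref{thm:YZ} shows that $M$ is closed, $\RR^3$ or $S^1\times\RR^2$. In case (i), take a full system $\cS$ in the compact manifold. The components of $M_\cS$ are irreducible, and by Theorem~\ref{thm:A} they carry complete metrics with $R>0$. So case (ii) applies to each of them.
\end{proof}

\section{Stable surfaces and harmonic functions}\label{sec:ends}

We will use the following facts about $W$. It is irreducible and has one end. Every closed connected surface in it separates. No sphere encloses the core $S^1\times\{0\}$.

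\subsection{Stable surfaces}

The following lemma rests on an argument of Fischer-Colbrie~\cite{FC}. For part (a), compare~\cite[Section~8]{GL}.

\begin{lem}\label{lem:surfaces}
Let $(\Sigma,\gamma)$ be a complete, connected, orientable, non-compact surface.
\begin{enumerate}[(a)]
\item Suppose that $\partial\Sigma=\emptyset$, and that $\int|\nabla\psi|^2+K_\Sigma\psi^2\ge0$ for all $\psi\in C^\infty_c$ supported outside some compact set. Then $\Sigma$ has finite topological type and infinite area.
\item Suppose that $\partial\Sigma\ne\emptyset$, and that for smooth functions $p,q\ge0$ and all $\psi\in C^\infty_c$,
$$\int_\Sigma|\nabla\psi|^2+K_\Sigma\psi^2+\int_{\partial\Sigma}k_g\psi^2\ge\int_\Sigma q\psi^2+\int_{\partial\Sigma}p\psi^2 .$$
Then $\int_\Sigma q+\int_{\partial\Sigma}p\le\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (b), an exhaustion argument gives a positive solution $\phi=e^v$ of $-\Delta\phi+K_\Sigma\phi=q\phi$ with $\partial_\nu\phi+k_g\phi=p\phi$. In case (a), take a positive function solving the equation with $q=0$ outside a compact set. Where the equation holds, the metric $\tilde\gamma=\phi^2\gamma$ has
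$$\tilde K\,d\tilde A=(q+|\nabla v|^2)\,dA,\qquad \tilde k_g\,d\tilde s=p\,ds .$$

The metric $\tilde\gamma$ is complete. Otherwise there is a divergent $\tilde\gamma$-minimising geodesic of finite length. We may take it in the interior, because the boundary is convex, and in the region where the equation holds. Parametrise it by $\gamma$-arclength $s\in[0,\infty)$. The second variation formula with test function $\phi\psi$ gives $\int\phi(\psi'^2+2\psi\psi'')\,ds\le0$. Take $\psi=s\zeta(s/\ell)$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Then $\int_0^\ell\phi\le C\int_\ell^{2\ell}\phi$ for all $\ell$, which contradicts $\int_0^\infty\phi<\infty$.

In case (b), the double of $(\Sigma,\tilde\gamma)$ is a complete open surface of nonnegative curvature. By the Cohn-Vossen inequality its total curvature is at most $2\pi$, which proves the assertion.

In case (a), Huber's theorem shows that $\Sigma$ has finite type and that each end is conformally a half-cylinder. There write $\tilde\gamma=e^{2\omega}(dt^2+d\theta^2)$ for $t\ge1$. Denote averages over circles by bars, and put $y=\bar\omega'$. Then $-y'\ge(\bar v')^2$. The Cohn-Vossen inequality on $\{t\geq t_0\}$ gives $y(t_0)\ge0$. Integrating $\bar v'\le-ty'+1/(4t)$, we find $\bar v\le\bar\omega+\frac14\log t+C$. By Jensen's inequality, the $\gamma$-area of the end is at least $c\int_1^\infty t^{-1/2}dt=\infty$.
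\end{proof}

\begin{lem}\label{lem:exhaust}
For every $g\in\cP(W)$, each compact set lies in a compact domain with connected, strictly mean convex boundary.
\end{lem}

\begin{proof}
Let $K$ be a standard solid torus. Take enclosing bubbles $E_i$ for a fixed $h$ and for functions $k_i$ which vanish on an exhaustion of $W$. Their perimeters are bounded, by comparison with $K$. A subsequence converges locally smoothly to a domain whose boundary has finite area and is stable and minimal outside $\supp h$. By Lemma~\ref{lem:surfaces}(a), all components of this boundary are compact.

Let $\Sigma_i$ be a component of $\partial E_i$ which encloses $K$. It is not a sphere, so $h$ does not vanish identically on it. Hence a subsequence of $\Sigma_i$ converges to one of these compact components. For large $i$ we then have $k_i=0$ on $\Sigma_i$, so $H\ge0$ and $H\not\equiv0$. A short run of mean curvature flow makes $H$ positive.
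\end{proof}

\subsection{Harmonic functions}\label{subsec:harmonic}

Let $X$ be a complete, connected, one-ended $3$-manifold with corners, with $R\ge0$. We assume that its boundary consists of a compact connected face $B$ and a possibly empty minimal surface $T$, meeting orthogonally. We also assume:
\begin{itemize}
\item[$(*)$] every compact connected two-sided surface in $X$ whose boundary (possibly empty) lies in $T$ separates $X$.
\end{itemize}

Choose a proper function $\tau\geq0$ with $|\nabla\tau|\le1$ and $\partial_\nu\tau=0$ on $T$. For a large regular value $r$, remove the unbounded component of $\{\tau>r\}$, and let $X_r$ be the remaining component which contains $B$. Let $f=f_r$ be the harmonic function on $X_r$ equal to $0$ on $B$ and to $1$ on the new boundary, with the Neumann condition on $T$. By reflection, $f$ is $C^1$ up to the corners. By the maximum principle and $(*)$, its regular level sets $\Sigma_t$ are connected. Put
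$$F(t)=\int_{\Sigma_t}|\nabla f|^2,\qquad I(t)=\int_{\Sigma_t}\frac{|\nabla|\nabla f||^2}{|\nabla f|^2}.$$

Then $F'=\int_{\Sigma_t}\partial_\nu|\nabla f|$, so $F'^2\le FI$. Stern's inequality~\cite{St}, in the form with Neumann boundary of~\cite{BS}, says that
$$F''\ge\frac12\int_{\Sigma_t}\Big(\frac{|\nabla^2f|^2}{|\nabla f|^2}+R\Big)-2\pi\chi(\Sigma_t)$$
in the sense of distributions; see also~\cite{MW}. The boundary term is the integral of the mean curvature of $T$, and it vanishes here. By the refined Kato inequality,
\begin{equation}\label{eq:stern}
F''\ge\tfrac34I-2\pi\chi(\Sigma_t).
\end{equation}

Following You and Zhang~\cite{YZ1}, we bring in completeness through Hadamard's formula. The energy $\int|\nabla f_r|^2$ is nonnegative and nonincreasing in $r$. At regular values its derivative is $-\int_{\Sigma_1}|\nabla f_r|^2/|\nabla\tau|\le-F(1)$. Therefore
\begin{equation}\label{eq:hadamard}
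F(1)\to0\quad\text{along some sequence }r\to\infty .
\end{equation}
By elliptic estimates $F(0)$ stays bounded, and it tends to $0$ if $X$ is parabolic.

\begin{prop}\label{prop:parabolic}
Every metric in $\cP(W)$ is conformal to a parabolic metric in $\cP(W)$.
\end{prop}

\begin{proof}
Assume that $g$ is not parabolic. Let $X$ be the closure of the complement of a standard solid torus $K$, with $T=\emptyset$. The level sets are not spheres, so~\eqref{eq:stern} gives $F''\ge\frac34F'^2/F$. Thus $F^{1/4}$ is convex. Put $\delta=F(1)^{1/4}$, which is small along the sequence~\eqref{eq:hadamard}. Then $F\le C\delta^4$ on $[1-3\delta,1]$, with $C$ independent of $r$. By convexity, $|F'|\le C\delta^3$ on $J=[1-2\delta,1-\delta]$, and hence $\int_JI\le C\delta^3$.

Fix $\zeta\geq0$ supported in $(1,2)$ with $\int\zeta^2=1$, and set
$$\phi=\delta^{-1/2}\,\zeta\Big(\frac{1-f}\delta\Big)\,|\nabla f|^{1/2}.$$
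Every divergent path starting in $K$ has $\int\phi^2ds\ge1$. By the coarea formula,
$$\int|\nabla\phi|^2\le C\delta^{-3}\int_JF+C\delta^{-1}\int_JI\le C\delta^2 .$$
Since $1-f_r$ increases with $r$, the support of $\phi$ leaves every compact set as $r\to\infty$. So there are continuous functions $\phi_j\geq0$ with disjoint, locally finite, compact supports, with $\sum\|\nabla\phi_j\|_2<\infty$, and with $\int\phi_j^2ds\ge1$ on all these paths. Enlarging them slightly, we may assume that they are smooth.

Let $\mathcal D$ be the completion of $C_c^\infty$ in the Dirichlet norm. It is a space of functions because $g$ is not parabolic. The function of least energy in $\mathcal D$ lying above $\phi_j$ is the Green potential of a bounded nonnegative function supported in $\supp\phi_j$. Smoothing this density and doubling it, we get a smooth $U_j\in\mathcal D$ with $U_j\ge\phi_j$ and $\|\nabla U_j\|_2\le3\|\nabla\phi_j\|_2$, such that $-\Delta U_j\ge0$ is supported near $\supp\phi_j$.

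The sum $U=\sum U_j\in\mathcal D$ is smooth and positive, and $\sigma=-\Delta U\ge0$. So $U^4g$ has positive scalar curvature. It is complete, because $U\ge\phi_j$ for all $j$. Finally, if $\psi_i\in C_c^\infty$ tends to $U$ in $\mathcal D$, then $\psi_i/U\to1$ locally. Its Dirichlet energy for $U^4g$ is
$$\int U^2\Big|\nabla\frac{\psi_i}U\Big|^2=\int|\nabla\psi_i|^2-\int\frac\sigma U\psi_i^2 .$$
By Fatou's lemma, the upper limit is at most $\int|\nabla U|^2-\int\sigma U=0$.
\end{proof}

An annular end of a properly embedded surface in $W$ is \emph{essential} if its core circle, pushed far out, is nonzero in the first homology group $\ZZ^2$ of the end of $W$.

\begin{prop}\label{prop:essential}
Let $g\in\cP(W)$ be parabolic. Let $T\subset W$ be a connected, two-sided, non-compact, properly embedded surface of finite topological type which is minimal outside a compact set. Then $T$ has an essential end.
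\end{prop}

\begin{proof}
Suppose not. Represent the ends by minimal annuli $A_1,\dots,A_m$ outside a standard solid torus $K$, with core circles null-homologous in $W\setminus K$.

Cut $W$ open along $T$. Since $W$ has one end, every unbounded component of the complement of a compact set in the cut manifold contains the far part of a side of some $A_i$. So the cut manifold has at most $2m$ ends. Choose a compact domain $K'\supset K$, with boundary orthogonal to $T$, which contains $T\setminus\bigcup A_i$ and a $2$-chain bounded by each core circle. If $K'$ is large, the unbounded components $X$ of the cut manifold outside $K'$ are one-ended. After adding thin tubes to $K'$, the compact face of each $X$ is connected.

Each $X$ satisfies $(*)$. Indeed, a surface as in $(*)$ can be completed to a $2$-cycle of $W$ by a chain in $T\cup K'$. As $H_2(W)=0$, it has intersection number zero with every loop in the interior of $X$.

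Each $X$ is also parabolic, so $F(0)$ and $F(1)$ both tend to $0$ along the sequence~\eqref{eq:hadamard}. If all regular level sets had $\chi\le-1$, then~\eqref{eq:stern} would give $F''\ge2\pi$, and so $F(1/2)<0$. Hence $X$ contains a connected surface $\Sigma_X$ with $\chi\ge0$ separating its compact face from its end. This surface has to meet $T$, so it is a disc or an annulus.

The regions beyond the surfaces $\Sigma_X$ together form a neighbourhood of infinity in $W$. Its boundary $z$ is a $2$-cycle homologous to $\pm\partial K$ in $W\setminus\Int K$. It is made of the $\Sigma_X$ and of a chain in $\bigcup A_i$. Choose closed $1$-forms $\alpha,\beta$ on $W\setminus\Int K$ with $\int_{\partial K}\alpha\wedge\beta=1$. They are exact near each $A_i$, so we may choose them to vanish there. On the planar surface $\Sigma_X$ we then have $\alpha=dw$, and
$$\int_{\Sigma_X}\alpha\wedge\beta=\int_{\partial\Sigma_X}w\beta=0 .$$
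Thus $\int_z\alpha\wedge\beta=0$, a contradiction.
\end{proof}

\section{Exhaustion by solid tori: proof of Theorem~\ref{thm:B}}\label{sec:B}

By Proposition~\ref{prop:parabolic} we may fix a parabolic metric $g\in\cP(W)$. Following Harvey and Lawson~\cite{HL}, we work with functions whose Hessian has positive trace on every $2$-plane, and call them \emph{strictly $2$-convex}. Such a function is subharmonic, its regular sublevel sets are strictly mean convex, and its nondegenerate critical points have index at most $1$.

\subsection{Hulls}

Let $K$ be a standard solid torus. Let $h\ge0$ be a smooth compactly supported function which on $\partial K$ is at least the mean curvature of $\partial K$. Put
$$\Lambda\rho=\min_\Pi\tr_\Pi\nabla^2\rho-h|\nabla\rho|,$$
the minimum being over tangent $2$-planes. The operator $\Lambda$ is superadditive and positively homogeneous.

Let $D$ be a domain given by Lemma~\ref{lem:exhaust} which contains $K\cup\supp h$ in its interior. Let $\cF(D)$ be the set of smooth functions $\rho\ge0$ on $\Int D$ with $\Lambda\rho>0$ on $\{\rho>0\}$. Since $\Lambda\rho\ge0$ at the zeros of $\rho$, this is a convex cone. The \emph{hull} $\hat K(D)$ is the set of common zeros of its elements. Summing a series, we find a single $\rho\in\cF(D)$ whose zero set is $\hat K(D)$.

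Fix a smooth convex function $\theta$ which vanishes exactly on $(-\infty,0]$. If a surface has $H>h$ and $d$ is the signed distance to it, then $\Lambda(d+Cd^2)>0$ near any compact part of it, for large $C$. Applying $\theta$ to such a function, for a surface parallel to $\partial D$, shows that $\hat K(D)$ is compact. We may assume that $\rho$ is bounded away from $0$ near $\partial D$.

The hull contains $K$. Otherwise $\rho|_K$ would have a positive maximum, necessarily on $\partial K$, and there $\tr_{T\partial K}\nabla^2\rho\le H|\nabla\rho|\le h|\nabla\rho|$. Finally, the hull increases with $D$, since functions can be restricted.

\begin{lem}\label{lem:barrier}
There is no smooth surface through a point $x\in\hat K(D)$ which has $H>h$ at $x$ and has $\hat K(D)$ locally on its inner side.
\end{lem}

\begin{proof}
Suppose there is one, and set $\sigma=d+Cd^2-\mathrm{dist}(\cdot,x)^4+\epsi$. On a small ball $B_r(x)$ we have $\Lambda\sigma>0$. If $\epsi>0$ is small, then $\sigma<0$ on $\hat K(D)\cap (B_r\setminus B_{r/2})$. Let $\zeta$ be a cutoff function supported in $B_r$ and equal to $1$ on $B_{r/2}$. The errors which $\zeta$ causes in $\Lambda(\zeta\theta(\sigma))$ are supported in a compact set disjoint from $\hat K(D)$. So $\zeta\theta(\sigma)+A\rho\in\cF(D)$ for large $A$. But this function is positive at $x$.
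\end{proof}

A compact smooth domain $E$ is \emph{outward minimising} in an open set $O$ if $|\partial E|\le|\partial E'|$ whenever $E\subset E'\Subset O$.

\begin{lem}\label{lem:compactness}
Let $E_i$ be outward minimising in open sets which increase to $O$. Suppose that $\partial E_i$ is stable with prescribed mean curvature $h+\epsi_i$, where $0\le\epsi_i\to0$. Then a subsequence of $\partial E_i$ converges locally smoothly to a properly embedded stable surface in $O$ with $H=h$. Along each component, either the multiplicity is one, or it is two and $E_i$ is locally the thin region between the two sheets.
\end{lem}

\begin{proof}
Comparison with the union of $E_i$ and a ball bounds the area locally, and stability bounds the curvature locally. Two sheets with the complement of $E_i$ between them cannot approach each other, since filling the gap over a small disc would reduce the perimeter. So at most two sheets converge to any point, and if there are two then $E_i$ lies between them. Both have nonnegative outward mean curvature, so by the strong maximum principle their limits coincide near that point.
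\end{proof}

The next statement is a counterpart of the regularity of outermost trapped surfaces~\cite{AM,Ei}.

\begin{prop}\label{prop:regular}
The hull $\hat K(D)$ is a smooth compact domain with connected complement in $W$. It is outward minimising in $\Int D$, and its boundary is stable with $H=h$.
\end{prop}

\begin{proof}
Write $\hat K=\hat K(D)$. For a small regular value $t>0$, the compact domain $V=\{\rho\le t\}$ has $H>h+\epsi$ on its boundary, for some $\epsi\in(0,t)$. Let $s$ be much smaller than $\epsi$ and than the distance from $\hat K$ to $\partial V$. Let $\eta\ge0$ be supported in the $s$-neighbourhood of $\hat K$, and very large on a smaller smooth neighbourhood. Minimise $|\partial E|-\int_E(h+\epsi+\eta)$ over $E\subset V$. The minimiser is a smooth domain with $\hat K\subset\Int E$ and $E\subset\Int V$.

We claim that $\partial E$ is at distance more than $s$ from $\hat K$. If not, take a nearest pair $y\in\partial E$, $x\in\hat K$. Bend $\partial E$ slightly outwards at $y$, lowering its mean curvature by less than $\epsi/2$, so that $x$ is not a focal point. By the Riccati equation, the parallel surface through $x$ has $H\ge h(y)+\epsi/2-Cs>h(x)$. It has $\hat K$ on its inner side, which contradicts Lemma~\ref{lem:barrier}. So $\partial E$ is stable with $H=h+\epsi$.

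The vector fields $\nabla\rho/\sqrt{|\nabla\rho|^2+\delta^2}$ have nonnegative divergence. Letting $\delta\to0$, they show that intersecting a set $E'\Subset\Int D$ with $V$ does not increase its perimeter. Since $h+\epsi+\eta\geq0$, it follows that $E$ is outward minimising in $\Int D$. In particular $W\setminus E$ has no bounded component.

Now let $t\to0$. The domains $E$ converge to $\hat K$ in the Hausdorff sense, and Lemma~\ref{lem:compactness} applies. A component of multiplicity two would be a closed separating surface with points of $W\setminus E$ on both sides, which is impossible. So $\hat K$ is the smooth limit of the domains $E$, and it inherits their properties.
\end{proof}

\subsection{Hulls do not escape to infinity}

Let $D_j$ be an increasing exhaustion by domains as in Lemma~\ref{lem:exhaust}. Put $\hat K_j=\hat K(D_j)$, and let $\Omega$ be the closure of $\bigcup_j\hat K_j$.

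\begin{prop}\label{prop:bounded}
The set $\Omega$ is a locally finite disjoint union of compact domains.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:compactness}. Since the $\hat K_j$ increase, they cannot become thin, so the multiplicity is one. Thus $\Omega$ is a smooth domain, and $S=\partial\Omega$ is properly embedded and is the locally smooth limit of $S_j=\partial\hat K_j$. The component of $S_j$ enclosing $K$ is not a sphere, so it meets $\supp h$ by~\eqref{eq:stab}. Hence $S\ne\emptyset$. Since $W\setminus\hat K_j$ is connected, each compact component of $S$ bounds a compact component of $\Omega$. It remains to prove that $S$ has no non-compact component.

Suppose that it has one. By Lemma~\ref{lem:surfaces}(a), each non-compact component has finite type, and by Proposition~\ref{prop:essential} there is an essential annular end $A$. By the strong maximum principle, the non-compact components are disjoint from every $S_j$.

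\medskip\noindent
\emph{Step 1. A mean convex region with a sharp fold.}
Let $K'$ be a standard solid torus containing $\supp h$. Choose a compact subsurface $S_0\subset S$ which contains a neighbourhood of $S\cap K'$ and is a union of components of $S$ with their annular ends removed. We arrange that $A$ is one of the removed ends, and we let $c=\partial A\subset\partial S_0$.

For large $j$, the surface $S_j$ is a normal graph near $S_0$, of height $w_j\ge0$. The function $w_j$ tends to $0$ smoothly and is positive near $\partial S_0$. From the closure of $\Omega\setminus\hat K_j$, remove the thin layer over $S_0$. We cut the layer off along bands whose cross-section over each point of $\partial S_0$ is, in Fermi coordinates, a circular arc of angle $2\pi/3$ joining the two sheets and convex for the remaining region. Call this region $N$. For large $j$ it is disjoint from $K'$, so apart from the bands its boundary is minimal.

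Rescaled by $1/w_j$ about any of their points, the bands converge smoothly to a piece of a round cylinder. We can therefore fix $j$ so that the bands are strictly mean convex and
\begin{equation}\label{eq:cross}
\int H\,ds>\tfrac35\pi\quad\text{along every arc crossing a band.}
\end{equation}
The bands meet the rest of $\partial N$ in convex corners. A $C^2$-small, compactly supported conformal change makes the adjacent faces strictly mean convex near the corners, and we then round the corners off. Now $N$ is complete with smooth boundary, $R>0$ and $H\ge0$, and~\eqref{eq:cross} still holds. The bands separate a compact part of $\partial N$, lying in $S_j$, from the rest of $\partial N$, which contains the far part of $A$.

\medskip\noindent
\emph{Step 2. A minimal surface across the fold.}
Since $A$ is essential, there is a class $a\in H^1(W\setminus K';\ZZ)$ with $a(c)\ne0$. Exhaust $N$ by smooth compact domains $N_i$, each compact part of $\partial N$ lying in $\partial N_i$ for large $i$. Minimise area in the class of $H_2(N_i,\partial N_i;\ZZ)$ dual to $a$. The minimiser is a sum of smooth two-sided stable minimal surfaces with free boundary~\cite{Gr}. One of them, say $\Sigma_i$, has nonzero intersection number with $c$.

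It therefore meets every loop in $\partial N_i$ parallel to $c$. This has two consequences. First, $\Sigma_i$ reaches arbitrarily far along $A$ as $i\to\infty$. Second, some component of $\partial\Sigma_i$ crosses the band over $c$ and enters the part of $\partial N$ lying in $S_j$. Being a closed curve, it has to cross a band again in order to leave. So $\partial\Sigma_i$ contains an arc $\alpha_i$, in a fixed compact set, with $\int_{\alpha_i}H\,ds>\frac65\pi$.

Base $\Sigma_i$ at an endpoint of $\alpha_i$. By the curvature estimates for area minimisers, a subsequence converges to a complete, connected, non-compact, two-sided stable minimal surface $\Sigma$ immersed in $N$, with nonempty free boundary. By the Gauss equation, its stability inequality gives the hypothesis of Lemma~\ref{lem:surfaces}(b) with $q=R/2$ and $p=H_{\partial N}$. Hence
$$\frac12\int_\Sigma R+\int_{\partial\Sigma}H_{\partial N}\le\pi .$$
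If the arcs $\alpha_i$ have bounded length, the second integral is at least $\frac65\pi$. If not, $\partial\Sigma$ contains a ray of infinite length which stays in a compact subset of $N$. A collar of this ray has infinite area, so the first integral is infinite. Both cases are impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $K_1\subset K_2\subset\cdots$ be an exhaustion by standard solid tori, and let $\Omega_j\supset K_j$ be the corresponding sets from Proposition~\ref{prop:bounded}. Choose compactly supported functions $0\le\chi_j\le1$ such that $\chi_j=1$ near $K_j\cup\supp\chi_{j-1}$, and such that the closure $Z_j$ of $\{0<\chi_j<1\}$ misses $\Omega_{j+1}$. This is possible because the components of $\Omega_{j+1}$ are compact and locally finite.

Using the hull of $K_j$ in a large domain, we find a function $\rho_j\ge0$ defined near $\supp\chi_j$. It vanishes on $K_j$, is positive outside $\Omega_j$, and is strictly $2$-convex where it is positive. Set
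$$\rho=\sum_{j\ge1}A_j\,(\chi_j\rho_j+1-\chi_j),\qquad A_j\ge1 .$$
The sum is locally finite and $\rho$ is proper. The Hessian of the $j$th term has nonnegative trace on all $2$-planes, except possibly on $Z_j$. There the next term is strictly $2$-convex. Choosing the $A_j$ inductively, we make $\rho$ strictly $2$-convex on every $Z_j$.

On the compact set $M_j=\{\chi_{j-1}=0,\ \chi_j=1\}$, where $\chi_0=0$, we have
$$\rho=a_j+\sum_{i\ge j}A_i\rho_i,\qquad a_j=\sum_{i<j}A_i .$$
So $\rho$ is strictly $2$-convex on $M_j$ except where $\rho=a_j$, and $\rho>a_j$ on the frontier of $M_j$. For small generic $\epsi_j>0$, the set $B_j=M_j\cap\{\rho\le a_j+\epsi_j\}$ is therefore a smooth union of components of $\{\rho\le a_j+\epsi_j\}$. Outside $\bigcup\Int B_j$ the function $\rho$ is strictly $2$-convex. Perturb it outside $\bigcup B_j$ so that it is a Morse function there, with distinct critical values. For $t>\epsi_1$ the set $\partial D_t$ misses all the $B_j$, which gives (i).

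As $t$ increases, the set $\{\rho\le t\}$ changes by the appearance of new components (we regard each $B_j$ as appearing at once) and by the attachment of $1$-handles. So the fundamental group of each component is a free factor in that of any later component containing it, and it injects into $\pi_1(W)=\ZZ$. It follows that $\pi_1(D_t)=\ZZ$, that no $1$-handle has both feet on $D_t$, and that each component which gets joined to $D_t$ is simply connected.

Since $\rho$ is subharmonic, these components have connected complement in $W$. Hence they are irreducible and have connected boundary. The simply connected ones are thus balls, and $D_t$ is a solid torus. Its boundary separates $\partial K_1$ from infinity in $W\setminus\Int K_1\cong T^2\times[0,\infty)$. It is therefore incompressible there, and isotopic to a level torus. This proves (ii) and (iii). \qed

\section{Isotopies on the solid torus: proof of Theorem~\ref{thm:C}}\label{sec:C}

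Conformal metrics in $\cP(W)$ are isotopic, so it suffices to join two metrics which satisfy the conclusion of Theorem~\ref{thm:B}. Let $g$ be one of them.

A \emph{core} is a pair $(V,\gamma)$, where $V\subset W$ is a solid torus isotopic to a standard one and $\gamma$ is a smooth positive metric on $V$. In a path of cores, $V$ moves by an isotopy. Given a compact set $C$, we say that a core \emph{respects} $C$ if $C\subset\Int V$, $\gamma=g$ near $C$, and
$$Q^C_\gamma(\varphi):=Q_\gamma(\varphi)-\int_C(8|\nabla\varphi|^2+R\varphi^2)\ge0\quad\text{for all }\varphi .$$
For regular $t$, the core $(D_t,g)$ respects every compact subset of its interior.

\subsection{Crossing a critical value}

\begin{lem}\label{lem:crossing}
Let $t$ be a critical value as in Theorem~\ref{thm:B}(iii), and let $C=D_{t-1}$. For small $\epsi>0$, there is a path of cores respecting $C$ from $(D_{t-\epsi},g)$ to $(D_{t+\epsi},g)$.
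\end{lem}

\begin{proof}
In normal coordinates at the critical point,
$$\rho-t=ax_1^2+bx_2^2-cx_3^2+O(|x|^3),\qquad a,b,c>0 .$$
The solid torus approaches this point inside one nappe of a quadratic cone. That nappe is the cone over a strictly convex disc $\Gamma\subset S^2$. We take $\sqrt\epsi\ll\delta_1\ll\delta_2\ll1$.

Let $\zeta$ be a cutoff function equal to $0$ on $\{|x|\le\delta_1/2\}$ and to $1$ outside $\{|x|<\delta_1\}$. For $s\in[0,1]$, consider the component of $\{\rho-t\le\epsi(2s\zeta-1)\}$ containing $C$. For small $\epsi$, these domains form a strictly mean convex isotopy from $D_{t-\epsi}$ to a domain $V_-$. Put $V_+=D_{t+\epsi}$. The domains $V_\pm$ have a common main part, which ends in a common neck $\mathcal N\subset\{\delta_1\le|x|\le\delta_2\}$. They differ only in the balls attached at the inner end of the neck. In the metric $|x|^{-2}g$, the neck is as close as we like to a product $\Gamma\times[0,3\ell]$, with $\ell$ as large as we like. We work on $\mathcal N$ in this conformal gauge, with $\psi=|x|^{1/2}\varphi$.

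\medskip\noindent
\emph{Step 1. Making the neck round.}
Since $V_\pm$ is mean convex and $R>0$, the radial Hardy inequality gives
$$Q^C(\varphi)\ge\int_{V_\pm\setminus C}(8|\nabla\varphi|^2+R\varphi^2)\ge c_0\int_{\mathcal N}\psi^2,$$
with $c_0>0$ independent of $\delta_1,\delta_2,\epsi$.

On the middle third of the neck, deform the metric so that the cross-section passes slowly from $\Gamma$, through convex discs of the unit sphere, to a hemisphere and back. On a central segment we make it exactly the product of a hemisphere and an interval. We use the same deformation for $V_+$ and $V_-$. Throughout the deformation $R\ge1$ and $H\ge-o(1)$ on the neck. So $Q(\psi)\ge\frac12\int\psi^2$ for $\psi$ supported in the neck. At the end, this holds even if $\psi$ may jump across the central hemisphere.

Take functions with $\chi_1^2+\chi_2^2=1$, where $\chi_2$ is supported in the neck and equals $1$ on the middle third, and $|\nabla\chi_i|=O(1/\ell)$. Then, for large $\ell$,
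\begin{align*}
Q^C(\psi)&=Q^C(\chi_1\psi)+Q(\chi_2\psi)-8\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\psi^2\\
&\ge\tfrac12\big(Q^C(\chi_1\psi)+Q(\chi_2\psi)\big).
\end{align*}
The metric is unchanged on the support of $\chi_1$. So the deformation is a path of cores respecting $C$. At its end, the central hemisphere cuts $V_\pm$ into a positive piece $V_0$ on which $Q^C\ge0$, the same for both signs, and a positive ball $B_\pm$.

\medskip\noindent
\emph{Step 2. Exchanging the balls.}
Both $B_+$ and $B_-$ are balls attached to $V_0$ along the same disc. An isotopy of $W$ which is fixed near $V_0$ carries one onto the other, so we may regard them as two metrics on one ball. Capping the hemispherical face conformally with the unit half-ball gives two positive metrics on a smooth ball $\hat B$. Both are conformal to $|dx|^2$ in the same half-space chart, centred at a point $p\in\partial\hat B$. By Theorem~\ref{thm:compact}, they are joined by a path of positive metrics $\gamma_s$.

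After pulling back by diffeomorphisms which are the identity for $s=0,1$, we may assume that $\gamma_s(p)$ is a multiple of $|dx|^2$. Using a cutoff at scale $r$, replace $\gamma_s$ near $p$ by $(\det\gamma_s)^{1/3}|dx|^2$. This leaves the endpoints unchanged. On $\{|x|\le r\}$ we get $R=O(1/r)$ and $H=O(1)$, which are small in $L^{3/2}$ and $L^2$ respectively. By the Sobolev and trace inequalities, positivity is preserved for small $r$.

By Lemma~\ref{lem:ball}, the complement of a small half-ball about $p$ is then positive for all $s$. At $s=0,1$, shrinking the unit half-ball to this small one only adds a round half-cylinder to $B_\pm$, which preserves positivity. So we have a path of positive balls from $B_-$ to $B_+$, each conformal to a round half-cylinder near its face. Glue them conformally to $V_0$. The forms add, so we obtain a path of cores respecting $C$.
\end{proof}

Concatenating these paths with the regular stretches of $t\mapsto(D_t,g)$, we get a path of cores $(V_s,\gamma_s)$, $s\ge1$, which respects any given compact set for all large $s$. Do the same for the second metric $g'$, with parameter $s\le-1$. The solid tori $V_1$ and $V_{-1}$ are isotopic. By Theorem~\ref{thm:compact}, the two halves can therefore be joined into one path of cores $(V_s,\gamma_s)$, $s\in\RR$.

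\subsection{Attaching the end}

By isotopy extension, identify $W\setminus\Int V_s$ with $\partial V_s\times[0,\infty)$, continuously in $s$. Let $e_s$ be the flat metric of unit area conformal to $\gamma_s|_{\partial V_s}$. It depends continuously on $s$. The metric
$$(1+z)^2(e_s+dz^2),\qquad z\in[0,\infty),$$
is complete and has scalar curvature $2(1+z)^{-4}$. It is conformal to a flat half-cylinder, so its form $Q$ is nonnegative. Glue it conformally to $(V_s,\gamma_s)$, rescaling on the cylinder side only. The form of $\gamma_s$ controls the trace on $\partial V_s$, and hence the boundary term of the cylinder. So the glued metric is positive.

Smooth it near $\partial V_s$, continuously in $s$, and by so little that its form decreases by a factor of at most $2$. Call the result $g_s$, and write $R_s$, $L_s$, $G_s$ for the associated objects. After pulling back by the isotopy, the forms $Q_{g_s}$ vary norm-continuously on a fixed Hilbert space. Hence $G_s\sigma$ is continuous in $s$ in the $C^\infty_{loc}$ topology, for each $\sigma\in C_c^\infty$.

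It remains to choose conformal factors $u_s$ with $u_s^4g_s\in\cP(W)$ and $u_s\to1$ as $s\to\pm\infty$. We describe the choice for $s\to+\infty$. For any compact set $C$ and all large $s$, we have $g_s=g$ near $C$ and
\begin{equation}\label{eq:respect}
Q_{g_s}(\varphi)\ge\frac12\int_C(8|\nabla\varphi|^2+R\varphi^2).
\end{equation}

Let $G$ be the operator associated with $g$, and fix $\sigma\in C_c^\infty$. By~\eqref{eq:respect}, the functions $G_s\sigma$ subconverge in $C^\infty_{loc}$ to solutions of $Lw=\sigma$ with $\int|\nabla w|^2+Rw^2<\infty$. Such a solution is unique because $g$ is parabolic. Indeed, let $w$ be the difference of two of them. Test $Lw=0$ with $\zeta_i\arctan w$, where $0\le\zeta_i\le1$, $\zeta_i\to1$ and $\int|\nabla\zeta_i|^2\to0$. This gives $\int Rw\arctan w\le0$, so $w=0$. Therefore $G_s\sigma\to G\sigma$ as $s\to\infty$.

Next, let $\chi_\tau$ be a continuous family of cutoff functions increasing to $1$. By the maximum principle, $G(R\chi_\tau)$ increases with $\tau$ to a solution $w\le1$ of $Lw=R$. Then $1-w$ is a bounded nonnegative solution of $L(1-w)=0$. It is subharmonic, hence constant by parabolicity, and hence zero. Consequently, if $\tau(s)\to\infty$ slowly enough and $\sigma_s=R\chi_{\tau(s)}$, then $G_s\sigma_s\to1$ in $C^\infty_{loc}$.

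Make the analogous choice for $g'$ as $s\to-\infty$, and extend $\sigma_s\ge0$ continuously to all $s$. Choose also a continuous family of compactly supported functions $\sigma'_s\ge0$ with $R_s+\sigma_s'>0$. Put
$$u_s=G_s\sigma_s+\epsi(s)\,(1+G_s\sigma_s'),$$
where $\epsi(s)>0$ is continuous and decays so fast that the second term tends to $0$ in $C^\infty_{loc}$ as $s\to\pm\infty$. Then
$$L_su_s=\sigma_s+\epsi(s)(R_s+\sigma'_s)>0\qquad\text{and}\qquad u_s\ge\epsi(s).$$
So $s\mapsto u_s^4g_s$ is a path in $\cP(W)$. It converges to $g$ as $s\to+\infty$ and to $g'$ as $s\to-\infty$. This proves Theorem~\ref{thm:C}, and with it Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{BBMM}
\small

\bibitem[AB]{AB} K.~Akutagawa and B.~Botvinnik. The relative Yamabe invariant. \emph{Comm. Anal. Geom.} 10 (2002).

\bibitem[AM]{AM} L.~Andersson and J.~Metzger. The area of horizons and the trapped region. \emph{Comm. Math. Phys.} 290 (2009).

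\bibitem[BK]{BK} R.~Bamler and B.~Kleiner. Ricci flow and contractibility of spaces of metrics. arXiv:1909.08710.

\bibitem[BBM]{BBM} L.~Bessi\`eres, G.~Besson and S.~Maillot. Ricci flow on open 3-manifolds and positive scalar curvature. \emph{Geom. Topol.} 15 (2011).

\bibitem[BBMM]{BBMM} L.~Bessi\`eres, G.~Besson, S.~Maillot and F.~C.~Marques. Deforming 3-manifolds of bounded geometry and uniformly positive scalar curvature. \emph{J. Eur. Math. Soc.} 23 (2021). arXiv:1711.02457.

\bibitem[BS]{BS} H.~Bray and D.~Stern. Scalar curvature and harmonic one-forms on three-manifolds with boundary. arXiv:1911.06803.

\bibitem[CaL]{CL} A.~Carlotto and C.~Li. Constrained deformations of positive scalar curvature metrics, II. \emph{Comm. Pure Appl. Math.} 77 (2024). arXiv:2107.11161.

\bibitem[Ch]{Chen} S.~Chen. Uniformly positive scalar curvature on manifold interiors. arXiv:2610.07608.

\bibitem[CLX]{CLX} O.~Chodosh, Y.~Lai and K.~Xu. 3-manifolds with positive scalar curvature and bounded geometry. arXiv:2502.09727.

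\bibitem[ChL]{ChL} O.~Chodosh and C.~Li. Generalized soap bubbles and the topology of manifolds with positive scalar curvature. \emph{Ann. of Math.} 199 (2024).

\bibitem[Ei]{Ei} M.~Eichmair. Existence, regularity, and properties of generalized apparent horizons. \emph{Comm. Math. Phys.} 294 (2010).

\bibitem[FC]{FC} D.~Fischer-Colbrie. On complete minimal surfaces with finite Morse index in three manifolds. \emph{Invent. Math.} 82 (1985).

\bibitem[Gro]{Gro} M.~Gromov. Four lectures on scalar curvature. arXiv:1908.10612.

\bibitem[GL]{GL} M.~Gromov and H.~B.~Lawson. Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. \emph{Publ. Math. IH\'ES} 58 (1983).

\bibitem[Gr\"u]{Gr} M.~Gr\"uter. Optimal regularity for codimension one minimal surfaces with a free boundary. \emph{Manuscripta Math.} 58 (1987).

\bibitem[HL]{HL} F.~R.~Harvey and H.~B.~Lawson. $p$-convexity, $p$-plurisubharmonicity and the Levi problem. \emph{Indiana Univ. Math. J.} 62 (2013).

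\bibitem[Ko]{Ko} O.~Kobayashi. Scalar curvature of a metric with unit volume. \emph{Math. Ann.} 279 (1987).

\bibitem[LL]{LL} D.~Lee and P.~LeFloch. The positive mass theorem for manifolds with distributional curvature. \emph{Comm. Math. Phys.} 339 (2015).

\bibitem[Mar]{Mar} F.~C.~Marques. Deforming three-manifolds with positive scalar curvature. \emph{Ann. of Math.} 176 (2012).

\bibitem[MSY]{MSY} W.~Meeks, L.~Simon and S.-T.~Yau. Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature. \emph{Ann. of Math.} 116 (1982).

\bibitem[MW]{MW} O.~Munteanu and J.~Wang. Comparison theorems for 3D manifolds with scalar curvature bound. \emph{Int. Math. Res. Not.} (2023).

\bibitem[St]{St} D.~Stern. Scalar curvature and harmonic maps to $S^1$. \emph{J. Differential Geom.} 122 (2022).

\bibitem[Wa]{Wang} J.~Wang. Topology of 3-manifolds with uniformly positive scalar curvature. arXiv:2212.14383.

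\bibitem[WZ]{WZ} Z.~Wang and J.~Zhu. Quadratic scalar curvature decay and uniform positivity in dimensions four through seven. arXiv:2609.03676.

\bibitem[YZ1]{YZ1} J.~You and H.~Zhang. Topological rigidity of contractible 3-manifolds and handlebody interiors under nonnegative scalar curvature. arXiv:2607.25015.

\bibitem[YZ2]{YZ2} J.~You and H.~Zhang. On the classification of 3-manifolds admitting positive scalar curvature. arXiv:2612.20634.

\end{thebibliography}

\end{document}
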